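\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diam}{diam}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\tB}{\widetilde{\mathcal{B}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
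\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}

\begin{document}

\title[Stability of collapsing Ricci flow]{Stability of collapsing Ricci flow on closed locally homogeneous expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\M,g_0)$ be a closed Riemannian manifold whose universal cover is a homogeneous expanding Ricci soliton. Unless $g_0$ is Einstein with negative scalar curvature, its rescaled Ricci flow collapses. We prove that this behavior is stable in every dimension, under perturbations with no symmetry. Each solution that starts $C^0$-close to $g_0$ is immortal and, modulo diffeomorphisms, is asymptotic at a polynomial rate to a solution modeled on the same soliton. For all homogeneous expanders with compact quotients, this answers a question of Guenther, Isenberg, and Knopf.
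\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If $g(t)$ is an immortal solution of Ricci flow on a closed manifold, the rescaled metrics $t^{-1}g(t)$ may converge to a space of lower dimension. The basic examples are compact quotients of homogeneous expanding solitons, such as $\operatorname{nil}$, $\operatorname{sol}$, and $\mathbb{H}^2\times\R$. Work of Lott \cite{Lott07,Lott10} and of B\"ohm and Lafuente \cite{BL18} shows that homogeneous expanders arise as long-time limits in broad classes of solutions. Guenther, Isenberg, and Knopf \cite{GIK06} asked whether a collapsing solution of this kind is stable among perturbations that are not locally homogeneous. That question is the subject of this paper.

We first describe the solutions. Call a closed connected Riemannian manifold $(\M,g_0)$ a \emph{locally homogeneous expander} if its universal cover $\X$ is homogeneous and
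\begin{equation}\label{soliton}
\Rc+g_0=\tfrac12\mathcal{L}_\xi g_0
\end{equation}
for a vector field $\xi$ on $\X$. The field $\xi$ need not descend to $\M=\Gamma\backslash\X$. As we show in Section~\ref{Structure}, one can write
\begin{equation}\label{model}
\X=N\times\tB,\qquad g_0=g_{\B}+G,\qquad \Rc=-I+D.
\end{equation}
Here $N$ is a simply connected nilpotent Lie group with Lie algebra $\fn$, and $(\tB,g_{\B})$ is a symmetric space of nonpositive curvature. The tensor $G=G_b$ is a left-invariant metric on $N$ depending on $b\in\tB$. The endomorphism $D$ vanishes on $T\tB$ and is a positive derivation of $\fn$. With $1+2t=e^{2\tau}$, the Ricci flow of $g_0$ is
\begin{equation}\label{modelflow}
g_0(t)=e^{2\tau}\{g_{\B}+G(e^{-\tau D}\cdot,e^{-\tau D}\cdot)\}.
\end{equation}
So $(\M,(1+2t)^{-1}g_0(t))$ collapses along the orbits of $N$ to the compact orbifold $\B=\Gamma\backslash\tB$.

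\begin{example}
Let $\Lambda\in\operatorname{SL}(m,\mathbb{Z})$ be diagonalizable over $\mathbb{C}$, with an eigenvalue off the unit circle. The mapping torus of $\Lambda$ is a locally homogeneous expander with $N=\R^m$ and $\B=\mathcal{S}^1$. This includes $\operatorname{sol}$ geometry and the Inoue surfaces of type $S_M$.
\end{example}

\begin{example}
Let $\tB=U/K$ be irreducible and of noncompact type. Let $\Gamma'\subset U$ be a torsion-free cocompact lattice that preserves $\mathbb{Z}^m$ in some representation of $U$ on $\R^m$. Then the torus bundle $(\mathbb{Z}^m\rtimes\Gamma')\backslash(\R^m\times\tB)$ is a locally homogeneous expander. The trivial representation gives the product of a locally symmetric space and a flat torus.
\end{example}

\begin{example}
Compact quotients of nilsolitons and solvsolitons are locally homogeneous expanders, as are products of locally homogeneous expanders. In dimensions three and four, every aspherical Thurston geometry with compact quotients has a soliton metric, except $\widetilde{\operatorname{SL}}(2,\R)$ and its product with $\R$; see \cite{Lott07}.
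\end{example}

Stability is well understood when $g_0$ is Einstein; see \cite{Ye93,GIK02,Sesum06}. In the remaining cases, the results known to us are of three kinds. The first kind concerns the noncompact space $\X$: see \cite{GIK06,JPW16,WW16} for decaying perturbations of solitons, and \cite{Bamler15} for symmetric spaces. A perturbation lifted from $\M$ does not decay. The second kind assumes that the perturbed metric keeps a local symmetry \cite{HI93,Knopf09,LS14}. Closest to our work is that of Knopf \cite{Knopf09}, who proves stability among locally $\R^m$-invariant metrics for certain models whose fiber or base is one-dimensional. The third kind is special to dimension three. There Lott \cite{Lott26}, building on Bamler's curvature estimate \cite{Bamler18}, has recently described all immortal solutions on manifolds of flat, $\operatorname{nil}$, or $\operatorname{sol}$ type.

Our approach comes from \cite{Knopf09}. One rescales base and fiber at different rates, so that the collapsing solution becomes a fixed point. One then linearizes in DeTurck gauge and identifies the null space with the tangent space of a center manifold of stationary solutions. Two difficulties arise in our setting. First, the rescaling does not descend to $\M$, so it produces no autonomous equation on $\M$ for metrics without symmetry. We work instead on $\X$, where the rescaling shrinks the lattice $\Gamma\cap N$. The perturbation is then forced to be close to its average over the fibers. Second, the linearization couples the base metric, the connection, and the fiber metric through the bracket of $\fn$. We determine its sign for all models at once, by showing that Perelman's $\F$-functional does not decrease when an invariant metric is replaced by its associated graded metric.

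We prove the following results.

\begin{theorem}\label{Main}
Let $(\M,g_0)$ be a locally homogeneous expander of any dimension. There exist $\varepsilon,\kappa>0$ such that the following holds for every smooth metric $\tilde g$ on $\M$ with $\|\tilde g-g_0\|_{C^0(g_0)}<\varepsilon$.

The Ricci flow $\tilde g(t)$ with $\tilde g(0)=\tilde g$ exists for all $t\ge0$. There are a metric $g_\infty$ on $\M$ that is locally isometric to $g_0$, with Ricci flow $g_\infty(t)$, and diffeomorphisms $\Phi_t$ isotopic to the identity, such that
\begin{equation}\label{conclusion}
\sup_{\M}\ t^{k/2}\bigl|\nabla^k\bigl(\Phi_t^*\tilde g(t)-g_\infty(t)\bigr)\bigr|\le C_k\,t^{-\kappa}\qquad(k\ge0,\ t\ge1).
\end{equation}
The norm and the connection here are those of $g_\infty(t)$.
\end{theorem}

\begin{theorem}\label{Collapse}
Every solution in Theorem~\ref{Main} has curvature $\mathcal{O}(t^{-1})$ and diameter $\mathcal{O}(t^{1/2})$. Modulo diffeomorphisms, the lifts of $(1+2t)^{-1}\tilde g(t)$ to $\X$ converge smoothly and uniformly to $g_0$. The spaces $(\M,(1+2t)^{-1}\tilde g(t))$ converge in the Gromov--Hausdorff sense to $\B$ with a locally symmetric metric. If $\X$ has no de~Rham factor that is a hyperbolic plane, this metric is $g_{\B}$, whatever the perturbation.
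\end{theorem}

Both rest on a linear statement. Let $\mathring R$ be the action of the curvature on symmetric $2$-tensors, with $\mathring Rg=\Rc$. Call a tensor field on $\X$ \emph{invariant} if it is preserved by both $\Gamma$ and $N$.

\begin{theorem}\label{Linear}
On a locally homogeneous expander, the operator $\bL=\Delta+2\mathring R$ is nonpositive on invariant symmetric $2$-tensors. Its null space $\K$ in this class is tangent to a smooth family of invariant metrics, all of which are locally isometric to $g_0$.
\end{theorem}

We make no claim about locally homogeneous solutions that are far from a soliton, or about manifolds that carry no soliton metric.

Several of our tools are adapted from other work. Averaging over nilmanifold fibers goes back to \cite{CFG92}, and decay under Ricci--DeTurck flow on a collapsing fibration plays a part in \cite{Lott26}. The dimensional reduction of $\F$ is Lott's \cite{Lott10} when $N$ is abelian. Comparison with graded objects is in the spirit of \cite{Heber98,BL18,BL23}. The device of repeatedly changing the reference metric comes from \cite{CT94,Sesum06}.

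The paper is organized as follows. Section~\ref{Structure} derives (\ref{model}) from the structure theory of homogeneous solitons. Section~\ref{Rescaled} linearizes the rescaled flow and proves Theorem~\ref{Linear}. Section~\ref{Nonlinear} proves Theorems~\ref{Main} and~\ref{Collapse}.

\section{Structure of locally homogeneous expanders}\label{Structure}

\subsection{Results from the general theory}

Let $\mathcal{I}$ be the identity component of $\Isom(\X)$, and let $K$ be the stabilizer in $\mathcal{I}$ of a point $o$. Denote their Lie algebras by $\fg$ and $\fk$, and let $\fn$ be the nilradical of $\fg$. Since $\Isom(\X)$ has finitely many components, $\Gamma\cap\mathcal{I}$ is a cocompact lattice in $\mathcal{I}$. In particular, $\mathcal{I}$ is unimodular. We use three known results.

\begin{enumerate}
\item[(S1)] A homogeneous expanding soliton is diffeomorphic to Euclidean space, and some completely solvable Lie group acts on it simply transitively by isometries \cite{BL22,BL23,Jab15,Lauret11}. (Completely solvable means solvable, with all $\ad$ operators having real eigenvalues.)

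\item[(S2)] Identify $T_o\X$ with the complement of $\fk$ orthogonal for the Killing form of $\fg$, and split it $g_0$-orthogonally as $\fh\oplus\fn$. Then $\fu=\fk\oplus\fh$ is a reductive subalgebra. For $Y\in\fu$, put $\theta(Y)=\ad Y|_{\fn}$. Each transpose $\theta(Y)^t$ is a derivation of $\fn$, and an orthonormal basis $(Y_a)$ of $\fh$ satisfies
\begin{equation}\label{moment}
\sum_a[\theta(Y_a),\theta(Y_a)^t]=0.
\end{equation}
Moreover, $\Rc=-I+D$ at $o$, where $D$ is a derivation of $\fg$ that vanishes on $\fu$ and is symmetric and positive definite on $\fn$. This is the unimodular case of \cite[Theorem~4.6]{LL14}, which applies by \cite{Jab15}. For positivity, see \cite{Heber98,Lauret11}.

\item[(S3)] Suppose that no compact factor of a Levi subgroup of a connected Lie group acts trivially on the radical. Then every lattice meets the nilradical in a cocompact lattice \cite[Lemma~3.9]{Mostow71}; see also \cite{Geng15}.
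\end{enumerate}

\subsection{The collapsing fibration}

We identify vertical vectors on $N\times\tB$ with elements of $\fn$ by left translation. An $N$-invariant tensor field is then a tensor over $\tB$ built from the bundle $T\tB\oplus\fn$. Set $J=G^{-1}dG$. This is a $1$-form on $\tB$ with values in the $G$-symmetric endomorphisms of $\fn$. We give the bundle $\tB\times\fn$ the metric connection $\nabla=d+\frac12J$.

\begin{proposition}\label{structure}
The cover $\X$ has the form (\ref{model}), with the following properties.
\begin{enumerate}
\item $N$ is normal in $\Isom(\X)$, and $\Gamma\cap N$ is cocompact in $N$.
\item $\tB$ is a symmetric space of nonpositive curvature, $\nabla J=0$, and $\tr J=0$.
\item $D|_{\fn}$ is a constant derivation that is symmetric and positive for every $G_b$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (S2), the universal cover of $\mathcal{I}$ is a semidirect product $U\ltimes N$, and the isotropy group lies in $U$. Since $\X$ is simply connected, $\X=N\times\tB$ with $\tB=U\cdot o$. The factors are orthogonal, and $G_{u\cdot o}(v,v)=|\Ad(u^{-1})v|^2$. Because $D$ commutes with $\theta(\fu)$, we get~(3).

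Because $\X$ is contractible, $K$ is a maximal compact subgroup of $\mathcal{I}$. A compact normal subgroup of $\mathcal{I}$ therefore fixes every point, and so is trivial. Hence (S3) applies and gives (1). Unimodularity gives $\tr\theta=0$, whence $\tr J=0$.

For the rest of (2), write $\fu=\fz\oplus\fu_c\oplus\fu_{nc}$ as the sum of its center and its semisimple ideals of compact and noncompact type.

\textsc{Step 1.} We split the center. For endomorphisms $A,B$ of $\fn$, one has
\[
|[A,B]|^2-|[A^t,B]|^2=\tr([A^t,A][B,B^t]).
\]
By (\ref{moment}), and since $\theta(\fk)$ is skew, the centralizer of $\theta(\fu)$ is closed under transposition. So for $Z\in\fz$, the skew part $A$ of $\theta(Z)$ is a derivation commuting with $\theta(\fu)$. The maps $(n,b)\mapsto(e^{sA}n,b)$ are isometries that fix $o$ and commute with $U$. Thus $A=\theta(Z')$ for some $Z'\in\fz\cap\fk$. It follows that
\[
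\fz=(\fz\cap\fk)+\fz_s,\qquad \fz_s=\{Z\in\fz:\theta(Z)\text{ is symmetric}\}.
\]
For $Z\in\fz_s$, the form $W\mapsto\tr(\theta(Z)\theta(W))$ vanishes on $\fk+[\fu,\fu]$. It is positive at $Z$ if $Z\neq0$, since $\theta(Z)=0$ would make $Z$ central in $\fg$ and put it in $\fn$. Hence $\fz_s$ meets $\fk+[\fu,\fu]$ trivially, and $\fk=(\fz\cap\fk)\oplus(\fk\cap[\fu,\fu])$.

\textsc{Step 2.} We determine $\fk$. The compact group generated by $\fu_c$ has a fixed point in $\X$, hence in $\tB=N\backslash\X$. Being normal in $U$, it acts trivially on $\tB$. So $\fu_c\subset\fk$.

Choose a Cartan decomposition $\fu_{nc}=\fk'\oplus\fp'$ with $\fk\cap\fu_{nc}\subset\fk'$. Project the Lie algebra of the group in (S1) to the quotient $\fu_{nc}$ of $\fg$. Its image $\fs$ is completely solvable, and $\fu_{nc}=(\fk\cap\fu_{nc})+\fs$. An element of $\fs\cap\fk'$ acts on $\fs/(\fs\cap\fk')\cong\fp'$ by a skew operator with real eigenvalues, and so is zero. Therefore $\dim\fs=\dim\fp'$ and $\fk\cap\fu_{nc}=\fk'$.

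Thus $\fu=\fk\oplus\fp$, where $\fp=\fp'\oplus\fz_s$ satisfies $[\fk,\fp]\subset\fp$ and $[\fp,\fp]\subset\fk$. So $\tB$ is the product of a symmetric space of noncompact type and a Euclidean space.

\textsc{Step 3.} We show that $\theta(\fp)$ is symmetric. Apply the unitary trick on each common eigenspace of $\theta(\fz_s)$. This yields an inner product $G'$ on $\fn$ for which $\theta(\fk')$ is skew and $\theta(\fp)$ is symmetric. It follows that $\fk'$ and $\fp'$ are orthogonal for the Killing form of $\fg$. So are $\fp'$ and $(\fz\cap\fk)\oplus\fu_c$, because the latter commutes with $\fu_{nc}=[\fu_{nc},\fu_{nc}]$. So are $\fz_s$ and $\fk$, by Step~1. Hence $\fh=\fp$.

Write $G_o=G'(e^A\cdot,\cdot)$, with $A$ symmetric for $G'$. The function
\[
s\mapsto\sum_a|e^{(s/2)\ad A}\theta(Y_a)|^2_{G'}
\]
is convex. Its derivative vanishes at $s=0$ by the choice of $G'$, and at $s=1$ by (\ref{moment}). So it is constant, which forces $[A,\theta(Y_a)]=0$. Hence each $\theta(Y_a)$ is symmetric for $G_o$.

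We conclude that $J(Y)=-2\theta(Y)$ at $o$ for $Y\in\fp$. So $\nabla$ is the canonical connection of the homogeneous bundle $\tB\times\fn$, and the $U$-invariant tensor $J$ is parallel.
\end{proof}

Define a parallel nonnegative tensor on $\tB$ by $C_{ab}=\frac14\tr(J_aJ_b)$. The fibers are minimal and the horizontal distribution is integrable. The horizontal part of the equation $\Rc=-I+D$ therefore reads
\begin{equation}\label{basericci}
\Rc_{\B}=-I+C.
\end{equation}
In particular, $\ker C$ is tangent to a product of nonflat de~Rham factors of $\tB$. Since $G$ is constant along these factors, they are also de~Rham factors of $\X$.

By Proposition~\ref{structure}(1), the group $\Gamma N$ is closed in $\Isom(\X)$. So $\Gamma$ acts on $\tB$ through a discrete cocompact group, and $\B$ is a compact orbifold, possibly a point. We take all integrals over $\M$, with respect to $dm=d\mathrm{vol}_{g_0}$, and write $(\cdot,\cdot)$ and $\|\cdot\|_2$ for the $L^2$ inner product and norm. Because the fibers are minimal, the usual integrations by parts on the base remain valid for invariant tensors.

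\subsection{Rescaling and averaging}

Let $\varphi_\tau(n,b)=(e^{-\tau D}n,b)$, where $e^{-\tau D}$ is regarded as an automorphism of $N$. For a symmetric $2$-tensor $h$ on $\X$, put
\[
\cR_\tau h=e^{-2\tau}\varphi_{-\tau}^*h.
\]
If $h$ is $N$-invariant, then $\cR_\tau h=e^{-2\tau}h(e^{\tau D}\cdot,e^{\tau D}\cdot)$. Every isometry preserves $D=\Rc+I$. So $\cR_\tau$ preserves the space of invariant tensors, even though $\varphi_\tau$ need not normalize $\Gamma$.

\begin{definition}
A tensor $h$ on $\X$ is \emph{$\tau$-periodic} if $\cR_{-\tau}h$ is the lift of a smooth tensor on $\M$.
\end{definition}

Smooth invariant tensors are $\tau$-periodic for every $\tau$. Fix $\alpha\in(0,1)$, and let $\|\cdot\|$ denote the uniform $C^{2,\alpha}$ norm on $(\X,g_0)$. Let $d_0>0$ be the least eigenvalue of $D|_{\fn}$, with $d_0=1$ if $N$ is trivial.

\begin{lemma}\label{average}
For each $\tau\ge0$, there is a linear projection $h\mapsto\bar h$ from $\tau$-periodic tensors onto smooth invariant tensors such that
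\[
\|\bar h\|\le\|h\|\qquad\text{and}\qquad\|h-\bar h\|_{C^0}\le c\,e^{-d_0\tau}\|h\|,
\]
where $c$ is independent of $\tau$.
\end{lemma}

\begin{proof}
The tensor $h$ is preserved by the lattice $\Lambda_\tau=e^{-\tau D}(\Gamma\cap N)$. Let $\bar h$ be the average of $n^*h$ over $n\in\Lambda_\tau\backslash N$, with respect to the $N$-invariant probability measure. Then $\bar h$ is $N$-invariant. Also $\cR_{-\tau}\bar h$ is the average of $\cR_{-\tau}h$ over $\Lambda_0\backslash N$. This is $\Gamma$-invariant, because $\Gamma$ normalizes $N$ and $\Lambda_0$. Hence $\bar h$ is invariant. The first estimate holds because $N$ acts by isometries.

Along an orbit $N\times\{b\}$, choose an $N$-invariant orthonormal frame of $T\X$. By homogeneity, its covariant derivatives along the orbit are bounded independently of $b$. The components of $h$ in this frame are thus functions on $(\Lambda_\tau\backslash N,G_b)$ with gradients bounded by a multiple of $\|h\|$. Their means are the components of $\bar h$. The diameters of $(\Lambda_0\backslash N,G_b)$ are uniformly bounded, since $\Gamma$ acts cocompactly on $\tB$. Finally, $e^{-\tau D}$ multiplies $G_b$-lengths by at most $e^{-d_0\tau}$. The second estimate follows.
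\end{proof}

\section{Rescaled flow on invariant metrics}\label{Rescaled}

\subsection{Linearization at a stationary solution}

Let $t(\tau)=(e^{2\tau}-1)/2$. By (\ref{model}), the metrics $g_0(t(\tau))=\cR_{-\tau}g_0$ solve Ricci flow; this is (\ref{modelflow}). Given a background Ricci flow $\underline g(t)$, the \emph{Ricci--DeTurck flow} is
\begin{equation}\label{DeTurck}
\partial_tg=-2\Rc(g)+\mathcal{L}_Wg,\qquad W^k=g^{ij}\bigl(\Gamma^k_{ij}(g)-\Gamma^k_{ij}(\underline g(t))\bigr).
\end{equation}
Its linearization at $\underline g(t)$ is $\partial_tk=\Delta_\ell k$. Here
\[
\Delta_\ell k=\Delta k+2\mathring Rk-\Rc\circ k-k\circ\Rc
\]
is the Lichnerowicz Laplacian of $\underline g(t)$.

Take $\underline g(t)=g_0(t)$. For periodic $h$, let $k(t)$ be the bounded solution of the linear equation with $k(0)=h$, and define
\[
S_\tau h=\cR_\tau k(t(\tau)).
\]

\begin{lemma}\label{linearization}
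If $h$ is invariant, then $S_\tau h=e^{\tau\bL}h$.
\end{lemma}

\begin{proof}
By uniqueness, $k(t)$ is invariant. Hence $h(\tau)=S_\tau h$ satisfies
\[
\partial_\tau h=\Delta_\ell h-2h+Dh+hD,
\]
with all quantities computed for $g_0$. Since $\Rc=-I+D$, the right side is $\Delta h+2\mathring Rh$.
\end{proof}

\subsection{Variation of the $\F$-functional}

We identify symmetric tensors with endomorphisms by means of $g_0$, and put $Q(h)=-(\bL h,h)$. For a metric $g$ on $\M$, define
\[
\F(g)=\int_{\M}(R_g+|\nabla f|_g^2)\,dm,\qquad f=\log\frac{d\mathrm{vol}_g}{dm}.
\]
This is Perelman's functional \cite{Perelman02} with the measure held fixed.

\begin{lemma}\label{secondvariation}
If $g_s=g_0+sh+s^2k+\mathcal{O}(s^3)$, then
\[
\F(g_s)=\F(g_0)-s(\Rc,h)+s^2\bigl\{-(\Rc,k-\tfrac12h^2)-\tfrac14Q(h)+\tfrac12\|\dv h\|_2^2\bigr\}+\mathcal{O}(s^3).
\]
\end{lemma}

\begin{proof}
Perelman's formula is $\frac{d}{ds}\F=-\int\langle\Rc+\nabla^2f,\dot g\rangle\,dm$. It reduces the claim to the path $g_s=g_0(e^{sh}\cdot,\cdot)$, for which $g_s^{-1}\dot g_s=h$ and $f=\frac s2\tr h$. At $s=0$, the variation of $\Rc+\nabla^2f$ is $-\frac12\Delta_\ell h+\operatorname{sym}\nabla\dv h$. Hence the second derivative of $\F$ there is
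\[
(\Rc,h^2)+\tfrac12(\Delta_\ell h,h)+\|\dv h\|_2^2=-\tfrac12Q(h)+\|\dv h\|_2^2.\qedhere
\]
\end{proof}

An invariant metric $g$ is described by a base metric $\hat g$, a fiber metric $\hat G$, and an $\fn$-valued $1$-form $A$ on $\tB$ such that the vectors $Y-A(Y)$ are $g$-horizontal. Let $\mu$ denote the bracket of $\fn$, with $|\mu|^2=\sum_{i,j}|\mu(e_i,e_j)|^2$ in an orthonormal basis. The second fundamental form of the fibers is $-\frac12\Sigma$, where
\[
\Sigma(Y)=d\hat G(Y)+\hat G(\ad A(Y)\cdot,\cdot)+\hat G(\cdot,\ad A(Y)\cdot).
\]
Let $\mathcal{A}$ be O'Neill's integrability tensor, which vanishes when $A=0$. Finally, put $\hat f=\log(d\mathrm{vol}_{\hat g}/d\mathrm{vol}_{g_{\B}})$ and
\[
\F_{\B}(\hat g)=\int_{\M}(R_{\hat g}+|\nabla\hat f|^2)\,dm.
\]

\begin{lemma}\label{reduction}
For every invariant metric $g$, with norms computed using $g$,
\begin{equation}\label{reduced}
\F(g)=\F_{\B}(\hat g)-\int_{\M}\bigl(\tfrac14|\Sigma|^2+\tfrac14|\mu|^2+|\mathcal{A}|^2\bigr)\,dm.
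\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=\frac12\log\det(G^{-1}\hat G)$, so that $f=\hat f+\ell$. Since $J$ and $\ad A$ are trace free, the mean curvature vector of the fibers is $-\nabla\ell$. The fibers have scalar curvature $-\frac14|\mu|^2$. O'Neill's formula \cite[Chapter~9]{Besse87} gives
\[
R_g=R_{\hat g}-\tfrac14|\mu|^2-|\mathcal{A}|^2-\tfrac14|\Sigma|^2-|\nabla\ell|^2-2\Delta_{\hat g}\ell.
\]
After adding $|\nabla f|^2$, the terms involving $\ell$ are $2\langle\nabla\hat f,\nabla\ell\rangle-2\Delta_{\hat g}\ell$. This is a divergence for the measure $e^{-\hat f}d\mathrm{vol}_{\hat g}=d\mathrm{vol}_{g_{\B}}$, so its integral vanishes.
\end{proof}

\subsection{Linear stability of rescaled flow}

The eigenspaces of $D$ grade $T\X$, with $T\tB$ in degree $0$ and $\fn$ in positive degrees. Because $D$ is a derivation, $\mu$ has degree $0$, and $\ad v$ raises degree for each $v\in\fn$. An invariant symmetric tensor decomposes uniquely as
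\[
h=E^t+h_0+E,\qquad h_0=\eta\oplus\psi.
\]
Here $E$ strictly raises degree and $h_0$ commutes with $D$, while $\eta$ acts on $T\tB$ and $\psi$ acts on $\fn$. All of these are invariant. Note that $\langle[D,E],E\rangle>0$ wherever $E\ne0$.

The first lemma disposes of the off-diagonal part.

\begin{lemma}\label{offdiagonal}
$Q(h)\ge Q(h_0)+2([D,E],E)$.
\end{lemma}

\begin{proof}
Define invariant metrics
\[
g_s'=g_0(e^{sh_0}\cdot,\cdot)\qquad\text{and}\qquad g_s=g_s'\bigl((I+sE)\cdot,(I+sE)\cdot\bigr).
\]
We claim that
\begin{equation}\label{graded}
\F(g_s)\le\F(g_s').
\end{equation}
The two metrics have the same base metric, since $I+sE$ preserves $\fn$ and induces the identity on the quotient. The metric $g_s'$ has $A=0$, and its fiber metric $G'$ makes the eigenspaces of $D$ orthogonal. The fiber metric of $g_s$ is $\hat G=G'(\Theta\cdot,\Theta\cdot)$, where $\Theta=(I+sE)|_{\fn}$.

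Now $|\mu|_{\hat G}$ is the $G'$-norm of $\Theta\mu(\Theta^{-1}\cdot,\Theta^{-1}\cdot)$. This tensor is $\mu$ plus terms of positive degree, which are $G'$-orthogonal to $\mu$. So $|\mu|_{\hat G}\ge|\mu|_{G'}$. Similarly, the tensor $\Sigma$ of $g_s$ satisfies
\[
\Sigma(Y)(\Theta^{-1}\cdot,\Theta^{-1}\cdot)=dG'(Y)+G'(Z\cdot,\cdot)+G'(\cdot,Z\cdot),
\]
where $Z=\{d\Theta(Y)+\Theta\ad A(Y)\}\Theta^{-1}$ strictly raises degree. The last two terms are orthogonal to the block-diagonal tensor $dG'(Y)$. So $|\Sigma|\ge|dG'|$, and (\ref{graded}) follows from (\ref{reduced}).

Apply Lemma~\ref{secondvariation} to both sides of (\ref{graded}). For $g_s$, the linear term is $h$, and
\[
k=\tfrac12h_0^2+E^tE+E^th_0+h_0E.
\]
The Ricci tensor has degree $0$. Hence $(\Rc,h)=(\Rc,h_0)$, and
\[
-(\Rc,k-\tfrac12h^2)=\tfrac12(\Rc,EE^t-E^tE)=\tfrac12([D,E],E).
\]
Comparing coefficients of $s^2$ gives
\[
Q(h)\ge Q(h_0)+2([D,E],E)+2\|\dv h\|_2^2-2\|\dv h_0\|_2^2.
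\]

It remains to compare the divergences. For an invariant vector field $V$, one has $(\dv h,V)=-\frac12(h,\mathcal{L}_Vg_0)$. If $V$ is horizontal, then $\mathcal{L}_Vg_0=\mathcal{L}_Vg_{\B}+dG(V)$ has degree $0$. If $V$ is vertical, then $\mathcal{L}_Vg_0$ is twice the symmetric part of $dV-\ad V$, and has no component of degree $0$. Therefore $\dv h_0$ is the horizontal part of $\dv h$, and $\|\dv h\|_2\ge\|\dv h_0\|_2$.
\end{proof}

Let $Q_{\B}(\eta)=\|\nabla\eta\|_2^2-2(\mathring R_{\B}\eta,\eta)$, computed with the geometry of the base. Write $\psi\cdot\mu=\psi\mu-\mu(\psi\cdot,\cdot)-\mu(\cdot,\psi\cdot)$, and define a $1$-form on the base by $\beta_a=\frac12\tr(J_a\psi)$.

\begin{lemma}\label{diagonal}
One has
\[
Q(h_0)=Q_{\B}(\eta)+2(C,\eta^2)+\|\nabla\psi\|_2^2+\tfrac14\|[J,\psi]\|_2^2+\tfrac12\|\psi\cdot\mu\|_2^2+2\|\beta\|_2^2.
\]
\end{lemma}

\begin{proof}
We compute the coefficient of $s^2$ in each term of (\ref{reduced}) for $g_s'$. The proof of Lemma~\ref{secondvariation} applies on the base, so $\F_{\B}$ contributes
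\[
-\tfrac14Q_{\B}(\eta)+\tfrac12\|\dv_{\B}\eta\|_2^2.
\]
The action of $\psi$ on brackets is symmetric, and $|\mu|^2_{G'}=|e^{s\psi/2}\cdot\mu|_G^2$. So the bracket term contributes $-\frac18\|\psi\cdot\mu\|_2^2$.

Put $p=e^{s\psi/2}$. Then $dG'=G(J^s p\,\cdot,p\,\cdot)$, where
\[
J^s=\operatorname{sym}\{2(\nabla p)p^{-1}+pJp^{-1}\}=J+s\nabla\psi+\tfrac{s^2}{8}[\psi,[\psi,J]]+\mathcal{O}(s^3).
\]
The coefficient of $s^2$ in $|dG'|^2=(e^{-s\eta})^{ab}\langle J_a^s,J_b^s\rangle$ is therefore
\[
|\nabla\psi|^2+\tfrac14|[J,\psi]|^2-2\eta^{ab}\langle J_a,\nabla_b\psi\rangle+2\langle C,\eta^2\rangle.
\]
Because $J$ is parallel, $\langle J_a,\nabla_b\psi\rangle=2\nabla_b\beta_a$. After integration by parts, the term $-\frac14|\Sigma|^2$ contributes
\[
-\tfrac14\|\nabla\psi\|_2^2-\tfrac1{16}\|[J,\psi]\|_2^2-(\dv_{\B}\eta,\beta)-\tfrac12(C,\eta^2).
\]

By Lemma~\ref{secondvariation}, these three contributions add up to $-\frac14Q(h_0)+\frac12\|\dv h_0\|_2^2$. The formula for $\mathcal{L}_Vg_0$ in the previous proof gives $\dv h_0=\dv_{\B}\eta-\beta$. The terms involving $\dv_{\B}\eta$ cancel, which leaves the stated identity.
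\end{proof}

The base term is handled by Koiso's method \cite{Koiso78}; compare \cite[Chapter~12]{Besse87}.

\begin{lemma}\label{base}
One has $Q_{\B}(\eta)\ge0$. If $Q_{\B}(\eta)=(C,\eta^2)=0$, then $\eta=\sum_iq_i$, where the sum is over the hyperbolic plane factors of $\tB$ tangent to $\ker C$. Each $q_i$ is pulled back from a trace-free and divergence-free tensor on the corresponding plane.
\end{lemma}

\begin{proof}
Let $T_{abc}=\nabla_c\eta_{ab}-\nabla_a\eta_{bc}$. At each point, let $(e_a)$ be any orthonormal eigenbasis of $\eta$, with eigenvalues $\lambda_a$. Koiso's Bochner formula is
\[
Q_{\B}(\eta)=\tfrac12\|T\|_2^2+\|\dv_{\B}\eta\|_2^2-\int_{\M}\sum_{a<b}\sec(e_a,e_b)(\lambda_a+\lambda_b)^2\,dm.
\]
This is nonnegative, because $\tB$ has nonpositive curvature.

Suppose that $Q_{\B}(\eta)=(C,\eta^2)=0$. Then $T=0$, and the image of $\eta$ lies in $\ker C$. Identify the tangent space at a point with $\fp$, and let $\fp_\lambda$ denote the eigenspaces of $\eta$. A plane is flat exactly when the vectors spanning it commute. Hence $[\fp_\lambda,\fp_{\lambda'}]=0$ unless $\lambda+\lambda'=0$.

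Fix an eigenvalue $\lambda\neq0$ and put $V=\fp_\lambda\oplus\fp_{-\lambda}$. Then $[V,V^\perp]=0$. By the Jacobi identity, $[V^\perp,V^\perp]$ annihilates $V$ and $[V,V]$ annihilates $V^\perp$. So $V$ is preserved by the holonomy algebra $[\fp,\fp]$. Since $V\subset\ker C$, it is a sum of nonflat irreducible factors.

The subspaces $\fp_{\pm\lambda}$ are abelian, so $\dim V$ is at most twice the rank of $V$. The dimension of a nonflat irreducible factor is its rank plus the number of its positive roots, counted with multiplicity. This exceeds twice the rank unless the factor is a hyperbolic plane. So $V$ is a sum of planes, and both $\fp_{\pm\lambda}$ are maximal abelian in $V$. Each of them is therefore a sum of lines, one in each plane.

Thus $\eta=\sum q_i$, with $q_i$ trace free and supported on the tangent space of the $i$th plane. The equation $T=0$ now says that $q_i$ is constant along the other factors and is a Codazzi tensor on its own. A trace-free Codazzi tensor is divergence free.
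\end{proof}

\subsection{The center manifold of stationary solutions}

\begin{proof}[Proof of Theorem~\ref{Linear}]
Lemmas~\ref{offdiagonal}--\ref{base} show that $Q\geq0$ on invariant tensors. The null space $\K$ is finite dimensional, because $\bL$ is elliptic on $\M$.

Let $a\in\K$. The same lemmas give $E=0$, so that $a=\sum q_i\oplus\psi$ with $q_i$ as in Lemma~\ref{base}. They also give $\nabla\psi=0$, $[J,\psi]=0$, and $\psi\cdot\mu=0$. Hence $d\psi=0$. So $\psi$ is a constant derivation of $\fn$ that commutes with $D$ and is symmetric for every $G_b$.

Let $\gamma_i$ be the metric of the $i$th plane, which has curvature $-1$ by (\ref{basericci}). The tensor $q_i$ is bounded together with all its derivatives. The metric $e^{2u}(\gamma_i+q_i)$ has curvature $-1$ precisely when
\[
\sec(\gamma_i+q_i)-\Delta_{\gamma_i+q_i}u+e^{2u}=0.
\]
The linearization in $u$ at the origin is $2-\Delta$, which is invertible on uniform H\"older spaces. The linearization in $q_i$ vanishes, because $q_i$ is trace free and divergence free. For small $a$, there is thus a unique small bounded solution $u_i$. It depends smoothly on $a$ in every $C^k$ norm, and is $\mathcal{O}(|a|^2)$.

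Let $g_{\B,a}$ be obtained from $g_{\B}$ by replacing each $\gamma_i$ with $e^{2u_i}(\gamma_i+q_i)$. Define
\begin{equation}\label{family}
g_a=g_{\B,a}+G(e^\psi\cdot,\cdot)=g_0+a+\mathcal{O}(|a|^2).
\end{equation}
The group $\Gamma$ preserves $a$ and permutes the planes. By uniqueness of the $u_i$, the metric $g_a$ is invariant.

Each new metric on a plane is complete with curvature $-1$. So there is a diffeomorphism $\sigma$ of $\tB$, moving only those factors, with $\sigma^*g_{\B}=g_{\B,a}$. Recall that $G$ is constant along them. Hence the map $(n,b)\mapsto(e^{\psi/2}n,\sigma(b))$ pulls $g_0$ back to $g_a$.
\end{proof}

\begin{remark}\label{stationary}
This last map commutes with $\varphi_\tau$. So the Ricci flow of $g_a$ is $g_a(t(\tau))=\cR_{-\tau}g_a$. In other words, each $g_a$ is stationary for the same rescaling as $g_0$.
\end{remark}

\section{Convergence and stability without symmetry}\label{Nonlinear}

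\subsection{Estimates for one time step}

Fix $T>0$. Given $a\in\K$ and a $\tau$-periodic tensor $h$, solve (\ref{DeTurck}) with background $g_a(t)$ and initial metric $g_a+h$. Call the solution $g(t)$, and put
\[
\Psi_a(h)=\cR_Tg(t(T)).
\]
This metric is $(\tau+T)$-periodic, and $\Psi_a(0)=g_a$ by Remark~\ref{stationary}.

\begin{lemma}\label{onestep}
There exist $\delta_T,C_T>0$, independent of $\tau\geq0$, such that every $\tau$-periodic $h$ satisfies
\begin{equation}\label{smoothing}
\|S_Th\|\le C_T\|h\|_{C^0}.
\end{equation}
Moreover, if $|a|+\|h\|\le\delta_T$, then $g(t)$ exists on $[0,t(T)]$, satisfies $\|g(t)-g_a(t)\|\le C_T\|h\|$ there, and
\begin{equation}\label{quadratic}
\|\Psi_a(h)-g_a-S_Th\|\le C_T(|a|+\|h\|)\|h\|.
\end{equation}
\end{lemma}

\begin{proof}
The equations descend to the closed manifold $\varphi_\tau\Gamma\varphi_{-\tau}\backslash\X$, so the maximum principle applies. We use Schauder estimates on unit balls of $\X$ rather than on the quotient. The metrics $g_a(t)$, for $0\le t\le t(T)$, have uniformly bounded geometry on $\X$, so the constants do not depend on $\tau$. The maximum principle and interior estimates give (\ref{smoothing}).

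The difference $k=g(t)-g_a(t)$ satisfies
\[
\partial_tk=\Delta_\ell k+k*\nabla^2k+\nabla k*\nabla k+\Rm*k*k.
\]
Here the operators are those of $g_a(t)$, and the contractions have coefficients that depend smoothly on $k$. The coefficients of $\Delta_\ell$ differ from those for $g_0(t)$ by $\mathcal{O}(|a|)$ in every $C^j$ norm.

Write the equation as the linear one for $g_0(t)$ with a source term. The parabolic $C^\alpha$ norm of the source is at most a constant times $(|a|+\nu)\nu$, where $\nu$ is the parabolic $C^{2,\alpha}$ norm of $k$, assumed small. The Schauder estimate gives $\nu\le C\|h\|+C(|a|+\nu)\nu$. For small $\delta_T$, a continuity argument yields existence and $\nu\le2C\|h\|$. Applying the same estimate to the difference between $k$ and the linear solution gives (\ref{quadratic}).
\end{proof}

\subsection{Convergence and stability of rescaled flow}

\begin{proof}[Proof of Theorem~\ref{Main}]
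Let $\Pi$ be the $L^2$ projection of invariant tensors onto $\K$. For a $\tau$-periodic tensor $h$, put $Ph=\Pi\bar h$. By Lemma~\ref{average}, $P$ is bounded independently of $\tau$. The proof has four steps.

\textsc{Step 1.} We show that the linearized flow eventually contracts $\ker P$. The operator $\bL$ is self adjoint and elliptic on $\M$, and it preserves invariant tensors. By Theorem~\ref{Linear}, there is $\lambda_1>0$ such that $\bL\le-\lambda_1$ on invariant tensors orthogonal to $\K$. For such a tensor $h'$ and all $T\ge1$, the spectral theorem and parabolic smoothing on $\M$ give
\[
\|e^{T\bL}h'\|\le C_1e^{-\lambda_1T}\|h'\|,
\]
with $C_1$ independent of $T$. Now let $h$ be $\tau$-periodic with $Ph=0$, and write $h=\bar h+(h-\bar h)$. Lemmas~\ref{average} and~\ref{linearization} and estimate (\ref{smoothing}) yield
\begin{equation}\label{contraction}
\|S_Th\|\le\bigl(C_1e^{-\lambda_1T}+cC_Te^{-d_0\tau}\bigr)\|h\|.
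\end{equation}

\textsc{Step 2.} We choose the reference metric. There exist $\delta_0,C_0>0$, independent of $\tau$ and $T$, with the following property. If $g$ is $\tau$-periodic and $|a'|+\|g-g_{a'}\|\le\delta_0$, then there is $a\in\K$ with
\begin{equation}\label{recenter}
P(g-g_a)=0\qquad\text{and}\qquad|a-a'|+\|g-g_a\|\le C_0\|g-g_{a'}\|.
\end{equation}
Indeed, the equation to be solved is $\Pi(g_a-g_{a'})=P(g-g_{a'})$. By (\ref{family}), the map $a\mapsto\Pi(g_a-g_0)$ is a diffeomorphism near $0$.

\textsc{Step 3.} We iterate. Fix $\lambda\in(0,\lambda_1)$. Choose $T\ge1$, then $\tau_0\ge1$, and then $\delta\in(0,\delta_T)$, so that each of the three numbers
\[
C_1e^{-\lambda_1T},\qquad cC_Te^{-d_0\tau_0},\qquad C_T\delta
\]
is at most $e^{-\lambda T}/(3C_0)$. We may assume that $C_0\geq1$ and $\delta\le\delta_0$. Put $\tau_j=\tau_0+jT$.

Suppose that $h_j$ is $\tau_j$-periodic, that $Ph_j=0$, and that $|a_j|+\|h_j\|\le\delta$. By (\ref{quadratic}) and (\ref{contraction}),
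\[
\|\Psi_{a_j}(h_j)-g_{a_j}\|\le C_0^{-1}e^{-\lambda T}\|h_j\|.
\]
By (\ref{recenter}), we may write $\Psi_{a_j}(h_j)=g_{a_{j+1}}+h_{j+1}$, where $h_{j+1}$ is $\tau_{j+1}$-periodic, $Ph_{j+1}=0$, and
\begin{equation}\label{iteration}
|a_{j+1}-a_j|+\|h_{j+1}\|\le e^{-\lambda T}\|h_j\|.
\end{equation}
In particular, $|a_{j+1}|+\|h_{j+1}\|\le|a_j|+\|h_j\|$. So once the iteration starts, it continues forever. By (\ref{iteration}), the $a_j$ converge to some $a_\infty$, and
\begin{equation}\label{decay}
|a_j-a_\infty|+\|h_j\|\le Ce^{-\lambda\tau_j}.
\end{equation}

To start it, run (\ref{DeTurck}) on $\M$ with background $g_0(t)$ and initial metric $\tilde g$. On a fixed time interval, this flow exists for all initial metrics sufficiently close to $g_0$ in $C^0$. At each positive time, it tends to $g_0(t)$ in every $C^k$ norm as $\|\tilde g-g_0\|_{C^0}\to0$; see \cite{Simon02,KL12,BG19}. So for small $\varepsilon$, the solution $\hat g(t)$ exists up to time $t(\tau_0)$, and the $\tau_0$-periodic metric $\cR_{\tau_0}\hat g(t(\tau_0))$ is as close to $g_0$ as we wish. Step~2 then provides the initial pair in the iteration.

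\textsc{Step 4.} We return to Ricci flow. Continue $\hat g(t)$ on $[t(\tau_j),t(\tau_{j+1})]$ as the solution of (\ref{DeTurck}) on $\M$ with background $g_{a_j}(t)$. Apply $\cR_{\tau_j}$ and use the time variable $e^{-2\tau_j}(t-t(\tau_j))$. By Remark~\ref{stationary}, this turns the problem into the one defining $\Psi_{a_j}$. Hence $\hat g(t)$ exists for all $t\geq0$, and $\cR_{\tau_j}\hat g(t(\tau_j))=g_{a_j}+h_j$.

Put $g_\infty=g_{a_\infty}$. By Lemma~\ref{onestep} and (\ref{decay}), $\|\cR_\tau\hat g(t(\tau))-g_\infty\|\le Ce^{-\lambda\tau}$ for $\tau\ge\tau_0$. Interior estimates give the same rate in every $C^k$ norm at the end of each time step, and Schauder estimates carry these bounds through the next step. Thus
\begin{equation}\label{allorders}
\|\cR_\tau\hat g(t(\tau))-g_\infty\|_{C^k(\X)}\le C_ke^{-\lambda\tau}\qquad(k\geq0,\ \tau\ge\tau_0).
\end{equation}

The DeTurck vector fields are smooth on $\M$ and piecewise smooth in time. Integrating them gives diffeomorphisms $\Phi_t$, continuous in $t$ and with $\Phi_0=\mathrm{id}$, such that $(\Phi_t^{-1})^*\hat g(t)$ solves Ricci flow on each time step. By uniqueness, this solution is $\tilde g(t)$, which is therefore immortal. Since $\cR_\tau g_\infty(t(\tau))=g_\infty$ and $e^{2\tau}=1+2t$, estimate (\ref{allorders}) gives (\ref{conclusion}) with $\kappa=\lambda/2$.
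\end{proof}

\begin{proof}[Proof of Theorem~\ref{Collapse}]
The curvature bound and the convergence on $\X$ follow from (\ref{allorders}), because $(\X,g_\infty)$ is isometric to $(\X,g_0)$.

By (\ref{conclusion}), the metrics $\Phi_t^*\tilde g(t)$ and $g_\infty(t)$ are bi-Lipschitz with constant tending to $1$. The projection
\[
(\M,(1+2t)^{-1}g_\infty(t))\longrightarrow(\B,g_{\B,a_\infty})
\]
lifts to a Riemannian submersion $\X\to\tB$. Its fibers have diameter $\mathcal{O}(e^{-d_0\tau})$, as in Lemma~\ref{average}. This gives the diameter bound and the Gromov--Hausdorff convergence.

Finally, the planes in Lemma~\ref{base} are de~Rham factors of $\X$. If there are none, then $g_{\B,a}=g_{\B}$ for all $a$.
\end{proof}

\begin{remark}
Neither kind of null direction can be discarded. On the product of a hyperbolic surface and a flat torus, the $q_i$ move the base in Teichm\"uller space, and $\psi$ changes the flat metric of the fiber. This is why $g_\infty$ is in general only locally isometric to $g_0$.
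\end{remark}

\end{document}
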